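\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\e}{\mathbf e}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\far}{\mathrm{far}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Rotational instability for wave maps]{On blow-up solutions to equivariant wave maps: rigidity, non-genericity, and rotational instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $k$-equivariant wave maps from $\R^{1+2}$ to $\mathbb S^2$, $k\ge2$, with smooth data of degree $k$ and energy close to that of the harmonic map. This class contains the blow-up solutions of Rodnianski--Sterbenz and Rapha\"el--Rodnianski, which are stable under corotational perturbations. We prove three results. First, every finite-time blow-up solution in the class concentrates at a rate close to the linear one. Second, blow-up is not generic: the data of globally smooth solutions form a dense $G_\delta$ set. Third, a global solution near a blow-up solution stops concentrating at a small scale, turns abruptly by a spatial angle close to $\pi$, and expands again. This confirms, for all $k\ge2$, a conjecture of Merle, Rapha\"el, and Rodnianski. The mechanism is the one exhibited by Kim and Kwon for the self-dual Chern--Simons--Schr\"odinger equation.
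\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wave maps from $\R^{1+2}$ to the sphere can become singular by concentrating a harmonic map. Among corotational maps this happens for an open set of data. The purpose of this paper is to show that the picture changes once the harmonic map is also allowed to rotate. We determine the approximate dynamics of all smooth blow-up solutions near the harmonic map (Theorem \ref{thm:rigid}), prove that generic solutions are global (Theorem \ref{thm:generic}), and describe how they avoid the singularity (Theorem \ref{thm:rot}).

\subsection{Equivariance reduction}

The wave map equation for $u:I\times\R^2\to\mathbb S^2\subset\R^3=\C\times\R$ is
\begin{equation}\tag{WM}\label{WM}
\partial_t^2u-\Delta u=(|\nabla u|^2-|\partial_tu|^2)u.
\end{equation}
It conserves the scale-invariant energy $E=\frac12\int_{\R^2}(|\partial_tu|^2+|\nabla u|^2)$. A map is \emph{$k$-equivariant} if, in polar coordinates,
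\[
u(t,r,\theta)=\big(e^{ik\theta}(v_1+iv_2)(t,r),\,v_3(t,r)\big).
\]
It is \emph{corotational} if moreover $v_2\equiv0$. Both symmetries are preserved by the flow. Much of the literature on \eqref{WM} uses the word equivariant for the smaller class. The distinction is essential here.

Let $\X$ be the set of $k$-equivariant data $(u_0,u_1)$ with
\[
|u_0|=1,\quad u_0\cdot u_1=0,\quad u_0(0)=-\e_3,\quad u_0-\e_3,\ u_1\in H^\infty(\R^2).
\]
With the $H^\infty$ topology, $\X$ is completely metrizable.

\subsection{Static solutions and self-duality}

\emph{Throughout the paper, $k\ge2$.} On $\X$ we have the Bogomol'nyi identity
\begin{equation}\label{bog}
E=4\pi k+\pi\int_0^\infty\Big(|\partial_tv|^2+\Big|\partial_rv-\frac kr(\e_3-v_3v)\Big|^2\Big)r\,dr.
\end{equation}
The minimizers are harmonic maps with a scale $\lambda>0$ and a phase $\gamma\in\R$. We combine these into one complex number:
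\begin{gather*}
\mu=\log\lambda+\frac{i\gamma}k,\qquad Q_\mu=(e^{i\gamma}H_\lambda,K_\lambda),\\
H_\lambda=\operatorname{sech}\Big(k\log\frac r\lambda\Big),\qquad K_\lambda=\tanh\Big(k\log\frac r\lambda\Big).
\end{gather*}
We work in the open, flow-invariant set
\[
\X_\epsilon=\{(u_0,u_1)\in\X:\ E<4\pi k+\pi\epsilon^2\}.
\]
For small $\epsilon$, a solution with data in $\X_\epsilon$ stays within $O(\epsilon)$ of $(Q_{\mu(t)},0)$ in the energy norm, for a smooth function $\mu(t)$. We fix this function in Lemma \ref{lem:dec}.

\subsection{Blow-up solutions and main results}

In the following statements, $\epsilon>0$ is sufficiently small depending on $k$, and implicit constants depend only on $k$.

\begin{thm}[Rigidity of blow-up]\label{thm:rigid}
Let $u$ be a solution with data in $\X_\epsilon$ that blows up at time $T\in(0,\infty)$. There is $t_0<T$ such that, for $t_0\le t\le t'<T$,
\[
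\Big|\mu(t')-\mu(t)-\log\frac{T-t'}{T-t}\Big|\lesssim\epsilon^{1/2}\Big(1+\log\frac{T-t}{T-t'}\Big).
\]
In particular, $\lambda(t)=(T-t)^{1+O(\epsilon^{1/2})}$ as $t\to T$.
\end{thm}

Our main result is that such solutions are exceptional.

\begin{thm}[Generic global regularity]\label{thm:generic}
The data in $\X_\epsilon$ whose solutions are smooth on all of $\R\times\R^2$ form a dense $G_\delta$ subset of $\X_\epsilon$.
\end{thm}

Every blow-up solution is therefore a limit of global solutions. All such approximations leave the blow-up regime in the same way.

\begin{thm}[Rotational instability]\label{thm:rot}
Let $u$ be as in Theorem \ref{thm:rigid}. Let $u_j$ be forward global solutions whose data converge in $\X$ to those of $u$. There are times $T_j\to T$ and nonzero real numbers $\eta_j\to0$ such that, for large $j$, we have $\lambda_j(T_j)\lesssim\epsilon|\eta_j|$ and
\[
\Big|\mu_j(t)-\mu_j(T_j)-\log\Big(1+i\frac{t-T_j}{\eta_j}\Big)\Big|\lesssim\epsilon^{1/2}\log\Big(2+\frac{|t-T_j|}{|\eta_j|}\Big)
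\]
for all $t$ in a neighborhood of $T$ that does not depend on $j$.
\end{thm}

Let us recall what was known. Blow-up for \eqref{WM} was first established by Krieger--Schlag--Tataru \cite{KST} for $k=1$ and by Rodnianski--Sterbenz \cite{RS} for $k\ge4$. The latter result was extended and sharpened as follows.

\begin{thm}[Rapha\"el--Rodnianski \cite{RR}, stated informally]
For each $k\ge1$, there is an open set of corotational data near the harmonic map whose solutions blow up in finite time. If $k\ge2$, then
\[
\lambda(t)=(c_k+o(1))(T-t)|\log(T-t)|^{-\frac1{2k-2}}.
\]
\end{thm}

These constructions give smooth data with energy arbitrarily close to $4\pi k$, so our theorems apply to them. Corotational dynamics has since been studied in depth; see for example \cite{JL} for soliton resolution and \cite{JLR,JYZ} for the relation between blow-up and radiation.

Less is known outside the corotational class. Merle--Rapha\"el--Rodnianski \cite[Comment 2 after Theorem 1.1]{MRR}, in their work on Schr\"odinger maps, conjectured that the solutions of \cite{RR} are unstable by rotation under generic equivariant perturbations. The conjecture is recalled in \cite{JLR}. It is posed as an open problem, in the setting $k=1$ and with the angle $\pi$, in \cite[Remark 1.6]{Kim}. The scenario is suggested by the geodesic approximation \cite{Ward} and by formal asymptotics for the Landau--Lifshitz--Gilbert equation \cite{BW}. In the opposite direction, Krieger--Miao--Schlag \cite{KMS} proved that some of the solutions of \cite{KST}, which have $k=1$ and limited regularity, are stable under a class of perturbations without symmetry. We know of no earlier proof that any solution of \cite{RS,RR} is unstable.

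\medskip
\emph{Comparison with the Chern--Simons--Schr\"odinger equation.}
\medskip

1. \emph{The mechanism.} For this self-dual equation, Kim and Kwon \cite{KK} proved that pseudoconformal blow-up is rotationally unstable. Their idea is to give the soliton a small angular velocity. The law $\lambda=|t|$ then becomes $\lambda=(t^2+\eta^2)^{1/2}$, and the phase becomes a multiple of $\arctan(t/\eta)$. We use the same deformation. In our notation it reads
\begin{equation}\label{ric}
\dot\mu=w,\qquad\dot w+w^2=0,\qquad\frac1w=t-T-i\eta.
\end{equation}
As in \cite{KK}, self-duality lets us work with first-order operators, and we compare two blow-up solutions by a Lyapunov functional with a virial correction.

2. \emph{Differences.} In \cite{KK} the deformation is realized by exact solutions, and the unstable family is built backward from the singular time with prescribed radiation. No such exact solutions are available for \eqref{WM}. We instead derive \eqref{ric} forward in time for arbitrary solutions. This is why the conclusion covers all blow-up solutions in $\X_\epsilon$.

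\medskip
\emph{Comments on Theorems \ref{thm:rigid}--\ref{thm:rot}.}
\medskip

1. \emph{Size and topology.} Only the excess energy is assumed small; higher norms may be arbitrarily large. Density is proved in $H^\infty$, so it also holds in every weaker topology on $\X_\epsilon$.

2. \emph{The angle.} Across the interval $|t-T_j|\le\epsilon^{-1/2}|\eta_j|$, whose length tends to zero, $\gamma_j$ changes by $\pm k\pi+O(\epsilon^{1/2}|\log\epsilon|)$. This is a rotation of the domain by approximately $\pi$.

3. \emph{Assumption $k\ge2$.} We use $H_\lambda\in L^2(r\,dr)$ throughout. For $k=1$ there are smooth blow-up solutions with faster rates \cite{Jeong}, and the conjecture of \cite{MRR} is not settled here. We also make no claim about the behavior of global solutions as $t\to\infty$.

\subsection{Strategy of the proof}

1. \emph{First-order formulation.} We write the two terms in \eqref{bog} as complex functions $p$ and $q$, using the Coulomb frame of \cite{CSU,GKT}; see \cite{BKT} for wave maps. The component of $p$ along $H_\lambda$ defines $w$. The law \eqref{ric} holds up to errors measured by one norm $\varrho$ of the radiation, at the $\dot H^2$ level.

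2. \emph{Control of the radiation.} We bound $\varrho$ near the axis using only conservation of energy and regularity of the incoming wave. The incoming wave is estimated along characteristics, in the spirit of \cite{CT}, with no information on the soliton. Near the axis we use a Morawetz multiplier that vanishes on outgoing waves at the starting time, so radiation emitted earlier plays no role. The sign comes from the repulsivity of the conjugated linearized operator, observed in \cite{RS}. It follows that, once $y=1/w$ is small, it moves in $\C$ with velocity close to $1$. Blow-up requires it to hit the origin.

3. \emph{Difference of two blow-up solutions.} If two solutions blow up at the same time, the difference of their complex parameters $w$ is controlled by the difference of the remaining variables. Prescribing the blow-up time thus imposes two real conditions. Letting it vary removes only one, and Baire's theorem gives Theorem \ref{thm:generic}.

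\subsection*{Organization of the paper}
Section \ref{sec:pre} introduces the Coulomb frame and Section \ref{sec:lin} contains the linear estimates. In Section \ref{sec:mod} we set up the modulation analysis and reduce the theorems to two propositions. These are proved in Sections \ref{sec:rad} and \ref{sec:diff}.

\section{Notations and preliminaries}\label{sec:pre}

\subsection{Basic notations}

An integral with no displayed measure is taken with respect to $r\,dr$ on $(0,\infty)$, and $\|f\|^2=\int|f|^2$. We also use $x=\log r$, the spaces $L^2_x$ and $H^1_x\subset L^\infty$ on the line, and the real inner product $(\cdot,\cdot)_x$ of $L^2_x$. Thus $\|f\|_{L^2_x}=\|f/r\|$. A dot denotes $d/dt$.

We drop the subscripts $\lambda,\mu$ when they are clear, and set
\[
\Phi=e^{i\gamma}H,\qquad\omega=(1+r/\lambda)^{-3/4}.
\]
Fixed-time estimates will be proved after rescaling to $\lambda=1$. Then
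\begin{equation}\label{decay}
\begin{gathered}
H\lesssim\min(r^2,r^{-2}),\qquad1-K\lesssim(1+r)^{-4},\\
\|\omega^{-1}H\|+\|\omega^{-1}r^{-2}H\|\lesssim1.
\end{gathered}
\end{equation}
Write $\mu=\mu_1+i\mu_2$ and $\partial_j=\partial/\partial\mu_j$. The vectors
\[
\partial_1Q=k(K\Phi,-H^2),\qquad\partial_2Q=k(i\Phi,0)
\]
are orthogonal and have length $kH$. Also $|\partial_i\partial_jQ|\lesssim H$.

\subsection{Local theory}

We use two standard facts about \eqref{WM}.

(i) Data in $\X$ have a unique maximal solution in $\X$, with forward lifespan $T_+$. The time-$t$ map $S(t)$ is a homeomorphism between open subsets of $\X$, and the flow is jointly continuous; see \cite{SS}.

(ii) There is $\epsilon_*>0$ such that, if $T_+<\infty$, then for every $\rho>0$ there are times arbitrarily close to $T_+$ at which some disc of radius $\rho$ contains energy at least $\epsilon_*$. This is small energy regularity \cite{Tao} combined with finite speed of propagation; see also \cite{ST}.

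\subsection{Coulomb frame}

Let $\e(t,r)$ be a unit vector tangent to $\mathbb S^2$ at $v(t,r)$, parallel in $r$, with $\e\to-\e_1$ as $r\to\infty$. We give a tangent vector $X$ the coordinate $X\cdot\e+iX\cdot(v\times\e)$. Put $a=v_3$, and let $\varphi$, $p$, $q$ be the coordinates of
\[
\e_3-v_3v,\qquad\partial_tv,\qquad\partial_rv-\frac kr(\e_3-v_3v).
\]
The covariant time derivative becomes $D_t=\partial_t+iA$, where $A=\partial_t\e\cdot(v\times\e)$.

To justify the normalization at infinity, compare $\e$ with $\e^0=\frac{v_1}{1+v_3}(v+\e_3)-\e_1$. In the frame $\e^0$, the vector $\e_3-v_3v$ has coordinate $v_1+iv_2$, and the connection form is $\pm(v_1dv_2-v_2dv_1)/(1+v_3)$. Where $a\ge0$, its $r$-component is at most $|\varphi||q|$, and $\int_0^\infty|\varphi||q|\,dr\lesssim\epsilon$ on $\X_\epsilon$. So $\e$ is obtained from $\e^0$ by integrating this component from infinity. Consequently $\e$ depends continuously on the data, $A(t,\infty)=0$, and
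\begin{equation}\label{phase}
|\varphi-(v_1+iv_2)|\lesssim\epsilon\quad\text{at the largest zero of }a.
\end{equation}

By \eqref{bog}, $\|p\|^2+\|q\|^2<\epsilon^2$. The covariant differential of $\e_3-v_3v$ is $-v_3\,dv$. Hence the unit vector $n=(\varphi,a)\in\C\times\R$ satisfies
\begin{align}
\partial_xn&=k(\e_3-an)+r\big(-aq,\Re(\bar\varphi q)\big),\label{nx}\\
\partial_tn&=\big(-ap-iA\varphi,\Re(\bar\varphi p)\big).\label{nt}
\end{align}
The compatibility condition, \eqref{WM}, and the curvature identity read
\begin{equation}\label{dirac}
\begin{gathered}
D_tq=\partial_rp+\frac{ka}rp,\qquad D_tp=\partial_rq+\frac{1-ka}rq,\\
\partial_rA=\Im\Big(\bar p\Big(q+\frac kr\varphi\Big)\Big).
\end{gathered}
\end{equation}
For the second equation, insert \eqref{nx} in $D_tp=(\partial_r+\frac1r)(q+\frac kr\varphi)+\frac{k^2}{r^2}a\varphi$. All these functions are smooth up to $r=0$. Since $k\ge2$, we have $p,\varphi=O(r^2)$ and $q=O(r)$ there.

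\section{Linearization at the harmonic map}\label{sec:lin}

\subsection{Linearized Bogomol'nyi equation}

For $d:\R\to\R^3$, let
\[
\mathcal A_\mu d=\partial_xd+k(d_3Q_\mu+K_\lambda d).
\]
If $\partial_xn=k(\e_3-n_3n)+f$, then $d=n-Q_\mu$ solves
\begin{equation}\label{deq}
\mathcal A_\mu d=f-kd_3d.
\end{equation}

\begin{lem}\label{lem:ode}
Let $\lambda=1$ and $\Omega\in\{1,r^{-1},\omega\}$. Then
\begin{align}
\|\Omega d\|_{H^1_x}&\lesssim\|\Omega\mathcal Ad\|_{L^2_x}+|d|_{x=0},\label{ode1}\\
\|\Omega d\|_{H^1_x}&\lesssim\|\Omega\mathcal Ad\|_{L^2_x}+|Q\cdot d|_{x=0}+\sum_{j=1,2}|(d,\partial_jQ)_x|.\label{ode2}
\end{align}
\end{lem}

\begin{proof}
The coefficient matrix of $\mathcal A$ converges exponentially to $\pm k\operatorname{diag}(1,1,2)$ as $x\to\pm\infty$. So the propagator from $x'$ to $x$ is $O(e^{-k|x-x'|})$ when $x'$ lies between $0$ and $x$. Since $|\partial_x\log\Omega|\le1<k$, Duhamel's formula and Young's inequality give \eqref{ode1}.

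The three functionals in \eqref{ode2} are bounded by $\|\Omega d\|_{H^1_x}$. It therefore suffices to see that they are independent on the three-dimensional kernel of $\mathcal A$. On the kernel, $\partial_x(Q\cdot d)=-2kK\,Q\cdot d$, and the first functional vanishes exactly on the span of $\partial_1Q,\partial_2Q$. The other two are independent on that span.
\end{proof}

\subsection{Factorization and coercivity}

Set
\[
L=\partial_r+\frac{kK}r=H\partial_rH^{-1},\qquad L^*=-(rH)^{-1}\partial_r\,rH.
\]
Then $LH=0$, and
\[
r^{1/2}LL^*r^{-1/2}=-\partial_r^2+W,\qquad W=\frac{k^2+\frac34-2kK}{r^2}.
\]
The potential is repulsive:
\begin{equation}\label{rep}
\tfrac34\le r^2W\lesssim1,\qquad\partial_r(r^2W)\le0,\qquad|\lambda\partial_\lambda W|\lesssim W.
\end{equation}

\begin{lem}[Local coercivity]\label{lem:hardy}
If $\int gH=0$, then for every $R>0$,
\[
\|g/r\|\lesssim\|\mathbf 1_{r<R}(R/r)^{1/4}Lg\|+R^{-1}\|g\|.
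\]
\end{lem}

\begin{proof}
Take $\lambda=1$ and call the right side $D$. Only the region $r<R$ needs an estimate. For $r_0\le R$ we have
\[
g=cH+g_0,\qquad c=\frac{g(r_0)}{H(r_0)},\qquad g_0=H\int_{r_0}^r\frac{Lg}H\,dr'.
\]
If $R\le2$, choose $r_0\in[R/2,R]$ with $|g(r_0)|\lesssim\|g\|/R$. If $R>2$, choose $r_0=1$. In both cases, on $r<R$ the map $rLg\mapsto g_0$ has kernel $O(e^{-k|x-x'|})$. Hence $\|\mathbf 1_{r<R}(R/r)^{1/4}g_0\|_{L^2_x}\lesssim D$. This finishes the first case. In the second, orthogonality and \eqref{decay} give
\[
|c|\lesssim\int_0^R|g_0|\frac{dr}r+\int_R^\infty|g|\frac{dr}r\lesssim D.\qedhere
\]
\end{proof}

\subsection{Virial correction}

\begin{lem}\label{lem:mor}
There are real quadratic forms $\mathcal M_\lambda$ on pairs $X=(g,q)$, related to each other by the $L^2$-scaling and satisfying $|\mathcal M_\lambda(X)|\lesssim\|X\|^2$, with the following property. Let $X\in C^1_tL^2$, with $\partial_rX,X/r\in L^2$, solve
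\[
\partial_tg+L^*_{\lambda(t)}q=f_1,\qquad\partial_tq-L_{\lambda(t)}g=f_2,\qquad(f_1,f_2)=f^\loc+f^\far.
\]
Then, at a time when $\lambda=1$,
\begin{multline*}
\frac d{dt}\mathcal M_\lambda(X)\le-c\|\omega X\|^2+C\Big|\int gH\Big|^2+C|\dot\lambda|\|X\|^2\\
+C\|\omega X\|\|\omega^{-1}f^\loc\|+C\|X\|\|f^\far\|.
\end{multline*}
\end{lem}

\begin{proof}
Let $\Pi$ be the orthogonal projection away from $H$, and define
\[
\mathcal Sg=\frac1{rH}\int_0^r(\Pi g)H\,r'dr'=-\frac1{rH}\int_r^\infty(\Pi g)H\,r'dr'.
\]
Then $L^*\mathcal Sg=-\Pi g$ and $\mathcal SL^*q=-q$. Use the first formula for $r<1$ and the second for $r>1$. The map $r\Pi g\mapsto\mathcal Sg$ then has kernel $O(e^{-(k-1)|x-x'|})$. Since $k-1>\frac34$, it follows from \eqref{decay} that $\Pi$ and $r^{-1}\mathcal S$ are bounded in each of the norms $\|\omega^j\cdot\|$, $j\in\{-1,0,1\}$. Since $|\lambda\partial_\lambda H|\le kH$, their $\lambda\partial_\lambda$-derivatives are bounded on $L^2$.

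Put $F=r^{1/2}\mathcal Sg$ and $m=\lambda^{-1}\int_0^r\omega^2dr'\le2$. Define
\[
\mathcal M_\lambda=\Re\int_0^\infty m\,r^{1/2}\bar q\,\partial_rF\,dr.
\]
We have
\begin{equation}\label{Fr}
r^{-1/2}\partial_rF=\Pi g+(kK-\tfrac12)r^{-1}\mathcal Sg.
\end{equation}
So $\mathcal M_\lambda$ is bounded, and the contributions of $\dot\lambda$ and of the sources are as stated. Apart from these, $\partial_tF=r^{1/2}q$ and $\partial_t(r^{1/2}q)=\partial_r^2F-WF$, which contribute
\[
-\frac12\int_0^\infty\Big(m'\big(r|q|^2+|\partial_rF|^2\big)-(mW)'|F|^2\Big)dr.
\]
The boundary terms vanish along sequences tending to $0$ and $\infty$, because $m\lesssim\min(r,1)$ and $r^{1/2}q,\partial_rF,F/r\in L^2(dr)$. Both $m/r$ and $r^2W$ are decreasing, so $-(mW)'\ge mW/r\ge\frac34\omega^2r^{-2}$. By \eqref{Fr}, the last display is at most $-c\|\omega(\Pi g,q)\|^2$. Replacing $\Pi g$ by $g$ costs $C|\int gH|^2$.
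\end{proof}

\section{Setup for modulation analysis}\label{sec:mod}

\subsection{Choice of modulation parameters}

\begin{lem}[Decomposition]\label{lem:dec}
For data in $\X_\epsilon$ there is $\mu\in\C$ such that $d=(\xi,\alpha)\coloneqq n-Q_\mu$ satisfies $(d,\partial_jQ_\mu)_x=0$ for $j=1,2$, and
\begin{equation}\label{dest}
\|d\|_{H^1_x}+\|v-Q_\mu\|_{H^1_x}\lesssim\epsilon,\qquad\|d/r\|_{H^1_x}\lesssim\|q/r\|.
\end{equation}
Modulo $2\pi i/k$, this parameter is unique, continuous in the data, and smooth along the flow.
\end{lem}

\begin{proof}
Rescale so that the largest zero of $a$ is at $x=0$, and first choose $\mu$ so that $d=0$ there. By \eqref{nx}, equation \eqref{deq} holds with $|f|\le r|q|$. Duhamel's formula gives $\sup_I|d|\lesssim\epsilon+\sup_I|d|^2$ on each interval $I\ni0$. By continuity $\|d\|_{L^\infty}\lesssim\epsilon$, and \eqref{ode1} gives $\|d\|_{H^1_x}\lesssim\epsilon$. The same argument applies to $v-Q_\mu$, whose value at $x=0$ is $O(\epsilon)$ by \eqref{phase}.

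The matrix $(\partial_iQ,\partial_jQ)_x$ is a fixed multiple of the identity. The implicit function theorem therefore yields the orthogonality conditions after an $O(\epsilon)$ change of $\mu$, together with uniqueness and regularity. For the last bound in \eqref{dest}, apply \eqref{ode2} with $\Omega=r^{-1}$, use $2Q\cdot d=-|d|^2$, and absorb the quadratic terms.
\end{proof}

By \eqref{dest} and fact (ii),
\begin{equation}\label{crit}
T_+<\infty\quad\Longrightarrow\quad\liminf_{t\to T_+}\lambda(t)=0.
\end{equation}

Define $w\in\C$ and $g$ by
\[
p=-kw\Phi+g,\qquad\int gH=0,
\]
and put
\[
\varrho=\|g/r\|+\|q/r\|,\qquad\nu=|w|+\varrho,\qquad\psi=q+\frac kr\xi,\qquad\Gamma=\dot\mu-w.
\]
Then
\begin{equation}\label{basic}
\begin{gathered}
\lambda|w|+\|g\|+\|\psi\|\lesssim\epsilon,\qquad\|p/r\|\lesssim\nu,\\
\|\psi/r\|\lesssim\varrho,\qquad|d|\lesssim\min(\epsilon,r\varrho).
\end{gathered}
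\end{equation}

\subsection{Modulation estimates}

Integrating the last equation of \eqref{dirac} from infinity gives $A=A^\circ+B$ and $B=A^\loc+A^\far$, where
\begin{gather*}
A^\circ=-k(1-K)\Im w,\\
A^\loc=-k\int_r^\infty\Im(\bar g\Phi)\frac{dr'}{r'},\qquad A^\far=-\int_r^\infty\Im(\bar p\psi)\,dr'.
\end{gather*}
For $\lambda=1$, Cauchy--Schwarz gives
\begin{equation}\label{Aest}
\begin{gathered}
|A^\circ|\lesssim|w|(1+r)^{-4},\qquad|A^\loc|\lesssim\varrho(1+r)^{-2},\qquad|A^\far|\lesssim\epsilon\varrho,\\
|A^\far(r)-A^\far(0)|\lesssim\nu\min(\epsilon,r\varrho).
\end{gathered}
\end{equation}
Since $\partial_t\Phi=k(K\Re\dot\mu+i\Im\dot\mu)\Phi$, the system \eqref{dirac} becomes
\begin{equation}\label{gq}
\begin{aligned}
\partial_tg+L^*q&=-\frac{k\alpha}rq-iAg+k\Xi\Phi,\\
\partial_tq-Lg&=\frac{k\alpha}rp-iAq,
\end{aligned}
\end{equation}
where
\[
\Xi=\dot w+kKw^2+w\Xi_0,\qquad\Xi_0=iB+kK\Re\Gamma+ik\Im\Gamma.
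\]

\begin{lem}[Modulation estimates]\label{lem:mod}
We have $|\dot\mu-w|\lesssim\varrho$ and $|\dot w+w^2|\lesssim\nu\varrho$.
\end{lem}

\begin{proof}
By \eqref{nt}, $\partial_tn=(\Re w)\partial_1Q+(\Im w)\partial_2Q+\mathcal R$, where
\[
\mathcal R=\big(-Kg-\alpha p-iB\Phi-iA\xi,\ \Re(\bar\Phi g+\bar\xi p)\big).
\]
Write $\Gamma=\Gamma_1+i\Gamma_2$. Differentiating the orthogonality conditions for $d$, we get
\begin{equation}\label{Gam}
k^2\|H\|_{L^2_x}^2\Gamma_j=(\mathcal R,\partial_jQ)_x+\sum_i\dot\mu_i(d,\partial_i\partial_jQ)_x.
\end{equation}
At $\lambda=1$, \eqref{basic} and \eqref{Aest} bound the right side by $C\varrho+C(\nu+|\Gamma|)\min(\epsilon,\varrho)$. Since $|w|\lesssim\epsilon$, the first estimate follows.

Next let $h=\lambda^{-k}H$. Then $Lh=0$ and $\lambda\partial_\lambda h=-k(1-K)h$. Integrating $r\partial_rH^2=-2kKH^2$ gives $k\int KH^2=\int H^2$. So differentiating $\int gh=0$ and using \eqref{gq} yields
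\begin{multline}\label{wdot}
ke^{i\gamma}\Big((\dot w+w^2)\int Hh+w\int\Xi_0Hh\Big)\\
=\int\Big(\frac{k\alpha}rq+iAg+k(\Re\dot\mu)(1-K)g\Big)h.
\end{multline}
Take $\lambda=1$. We have $|w\Xi_0|\lesssim\nu\varrho$. The first term on the right is at most $C\|\alpha/r^2\|\|q/r\|\lesssim\varrho^2$. The last term and the contributions of $A^\circ$ and $A^\loc$ are $O(\nu\varrho)$, thanks to their extra decay. Since $\int gh=0$, we may subtract $A^\far(0)$ from $A^\far$. Splitting the integral at $r=\epsilon/\varrho$, its contribution is at most
\[
C\nu\int_0^\infty\min(\epsilon,r\varrho)|g|\frac{dr}r\lesssim\nu\big(\epsilon\|g/r\|+\varrho\|g\|\big)\lesssim\nu\varrho.\qedhere
\]
\end{proof}

\subsection{Reduction of the theorems to two main propositions}

The first proposition controls the radiation on time intervals that are short compared with $1/|w|$.

\begin{prop}[Radiation estimate]\label{prop:rad}
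Given data in $\X_\epsilon$ and $T_*<\infty$, there is $\rho_0\in(0,1]$, locally uniform in the data, with the following property. If
\[
0<s_0\le\rho_0,\qquad[t-2s_0,t]\subset[0,T_*]\cap[0,T_+),\qquad s_0\sup_{[t-2s_0,t]}|w|\le\epsilon^{1/2},
\]
then $\int_{t-s_0}^t\varrho^2dt'\lesssim\epsilon^2/s_0$.
\end{prop}

We call a solution \emph{trapped} on $[t_0,T)$ if $T=T_+<\infty$ and, for all $t\in[t_0,T)$,
\begin{equation}\label{trap}
|(T-t)w(t)+1|\le C_0\epsilon^{1/2},\qquad\int_t^{(t+T)/2}(T-t')\varrho^2dt'\le C_0\epsilon.
\end{equation}
The constant $C_0=C_0(k)$ is fixed in the proof of Theorem \ref{thm:rigid}, which uses only Proposition \ref{prop:rad}. For two solutions $u^1,u^2$, we write $\delta f=f^1-f^2$.

\begin{prop}[Difference estimate]\label{prop:diff}
If $u^1,u^2$ have data in $\X_\epsilon$ and are trapped on the same interval $[0,T)$, then at $t=0$
\[
T|\delta w|\lesssim|\delta\mu|+(T/\lambda^1)^{1/2}\big(\|\delta g\|+\|\delta q\|\big).
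\]
\end{prop}

We assume both propositions for the rest of this section. Put $y=1/w$.

\begin{lem}[Propagation of the law \eqref{ric}]\label{lem:prop}
Suppose that $t_0<T_+$, $t_0+1\le T_*$, $|y(t_0)|\le\tau\le\frac1{10}\min(t_0,\rho_0)$, and
\begin{equation}\label{back}
|w|\le2|w(t_0)|\quad\text{on }[t_0-\tfrac1{10}|y(t_0)|,t_0].
\end{equation}
Then $w\neq0$ on $[t_0,t_0+3\tau]\cap[0,T_+)$, and for $t\le t'$ in this interval,
\begin{gather}
|y(t')-y(t)-(t'-t)|\lesssim\epsilon^{1/2}\big(t'-t+|y(t)|\big),\label{ylaw}\\
\int_t^{t'}\big(\epsilon^{-1}|y|\varrho^2+\epsilon^{-1/2}|\dot\mu-w|\big)dt''\lesssim1+\int_t^{t'}|w|\,dt''.\label{rlaw}
\end{gather}
\end{lem}

\begin{proof}
Let $Y=|y(t_0)|$ and $t_1=t_0+Y/4$. Consider an interval $I\subset[t_0,t_1]\cap[0,T_+)$, starting at $t_0$, on which $Y/2\le|y|\le2Y$. Cover it by $O(\epsilon^{-1/2})$ intervals of length $s_0=\epsilon^{1/2}Y/2$ with right endpoints in $I$. By \eqref{back}, Proposition \ref{prop:rad} applies to each of them. So $\int_I\varrho^2dt\lesssim\epsilon/Y$, and Lemma \ref{lem:mod} gives
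\[
\int_I\big(|\dot y-1|+Y|\dot\mu-w|\big)dt\lesssim\int_I(Y\varrho+Y^2\varrho^2)dt\lesssim\epsilon^{1/2}Y.
\]
Hence $\frac23Y\le|y|\le\frac43Y$ on $I$. By continuity, these bounds hold on all of $[t_0,t_1]\cap[0,T_+)$.

If $t_1<T_+$, it follows that \eqref{back} holds at $t_1$. We iterate, with $t_{l+1}=t_l+|y(t_l)|/4$, as long as $t_l\le t_0+3\tau$ and $t_l<T_+$. Since $|y(t_l)|\le\tau+\frac43(t_l-t_0)\le5\tau$, Proposition \ref{prop:rad} remains applicable. The $t_l$ cannot accumulate before $T_+$, because $w$ is continuous.

Consecutive steps have comparable lengths. So the steps meeting $[t,t']$ have total length $O(t'-t+|y(t)|)$, and their number is $O(1+\int_t^{t'}|w|\,dt'')$. Summing over them proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Take $T_*=T+1$ and $\tau=\frac1{20}\min(T,\rho_0)$. If $w$ were bounded on $[0,T)$, Proposition \ref{prop:rad} would give $\varrho\in L^2$ near $T$. Then $\dot\mu$ would be integrable, contrary to \eqref{crit}. So we can choose $t_0\in(T-\tau,T)$ with
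\begin{equation}\label{record}
|w(t_0)|=\max_{[0,t_0]}|w|>1/\tau.
\end{equation}
Lemma \ref{lem:prop} applies on $[t_0,T)$. In \eqref{ylaw}, let $t'\to T$ along a sequence on which $y\to0$. We obtain $|y(t)+T-t|\lesssim\epsilon^{1/2}(T-t)$. Together with \eqref{rlaw}, this proves the theorem. It also shows that $u$ is trapped on $[t_0,T)$, for a constant $C_0$ depending only on $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $\mathcal B\subset\X_\epsilon$ be the set of data whose solutions are trapped from time $0$. By the previous proof, the set $\{T_+<\infty\}$ is the union of the sets $S(t)^{-1}\mathcal B$ over rational $t\ge0$. The sets $\{T_+>N\}$ are open. By fact (i), Baire's theorem, and time reversal, it suffices to show that $\mathcal B$ is nowhere dense.

Suppose that $\mathcal B$ is dense in a nonempty open set $\mathcal O$, and fix $\mathbf u^*\in\mathcal B\cap\mathcal O$. After shrinking $\mathcal O$ around $\mathbf u^*$, the following hold.
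\begin{itemize}
\item The initial values of $(\mu,w,g,q)\in\C^2\times L^2\times L^2$ are continuous on $\mathcal O$, and $\lambda$ and $|w|$ are bounded above and below. By \eqref{trap}, the blow-up time $T$ is bounded on $\mathcal B\cap\mathcal O$.
\item All solutions from $\mathcal O$ exist on a common interval $[0,t_*]$. On it, $(\mu,w,g,q)$ is uniformly Lipschitz in time, by fact (i), \eqref{gq}, and Lemma \ref{lem:mod}.
\end{itemize}
We claim that any two data in $\mathcal B\cap\mathcal O$ satisfy
\begin{equation}\label{lip}
|\delta w|\le C_{\mathcal O}\big(|\delta\mu|+\|\delta g\|+\|\delta q\|+|\delta T|\big).
\end{equation}
This is trivial if $|\delta T|\ge t_*$. If $0\le\delta T<t_*$, apply Proposition \ref{prop:diff} to $u^1(\cdot+\delta T)$ and $u^2$, and use the Lipschitz bound.

Let $H,\Phi$ be those of $\mathbf u^*$. Choose a real $\chi\in C_c^\infty(0,\infty)$ with
\[
\int(1-\chi)H^2=0,\qquad kC_{\mathcal O}\|(1-\chi)H\|\le\tfrac12.
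\]
For $\zeta$ in a small disc about $0\in\C$, let $\mathbf u^\zeta\in\mathcal O$ have the same map $u_0$ as $\mathbf u^*$, and velocity $p=p^*-k\zeta\chi\Phi$. Its variables are
\[
\mu=\mu^*,\qquad w=w^*+\zeta,\qquad g=g^*+k\zeta(1-\chi)\Phi,\qquad q=q^*.
\]
For each $\zeta$, choose a sequence in $\mathcal B\cap\mathcal O$ that converges to $\mathbf u^\zeta$ and whose blow-up times converge. Call their limit $T(\zeta)$. Passing to the limit in \eqref{lip}, we find
\[
|\zeta-\zeta'|\le2C_{\mathcal O}|T(\zeta)-T(\zeta')|.
\]
Thus a disc is a Lipschitz image of a subset of $\R$. This is impossible, since such an image has zero area.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rot}]
Take $\rho_0$ valid near the data of $u$, and $\tau,t_0$ as in \eqref{record}. Since $w_j\to w$ uniformly on $[0,t_0]$, Lemma \ref{lem:prop} applies to $u_j$ on $J=[t_0,t_0+3\tau]$ for large $j$. We have $\Re y_j(t_0)<0$, and $\Re y_j(t_0+3\tau)>0$ by \eqref{ylaw}. So $y_j(T_j)=-i\eta_j$ for some $T_j\in J$ and real $\eta_j$. Here $\eta_j\ne0$ because $w_j$ is finite. By \eqref{ylaw},
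\begin{equation}\label{yj}
|y_j(t)-(t-T_j-i\eta_j)|\lesssim\epsilon^{1/2}|t-T_j-i\eta_j|\qquad\text{on }J.
\end{equation}
For each fixed $t\in[t_0,T)$, this gives
\[
\limsup_{j\to\infty}\big(|t-T_j|+|\eta_j|\big)\lesssim|y(t)|\lesssim T-t.
\]
Hence $T_j\to T$ and $\eta_j\to0$. The bound on $\lambda_j(T_j)$ follows from \eqref{basic}. The estimate for $\mu_j$ follows by integrating $w_j=1/y_j$ from $T_j$, using \eqref{yj} and \eqref{rlaw}.
\end{proof}

\section{Proof of the radiation estimate}\label{sec:rad}

In this section $|f|_2$ denotes the norm of $L^2(dr)$.

\subsection{Equations along characteristics}

Put
\[
P=r^{1/2}p,\qquad\phi=r^{1/2}q,\qquad\Psi_\pm=P\pm\phi,\qquad\Psi=(\Psi_+,\Psi_-),
\]
so that $|\Psi|_2\lesssim\epsilon$. With $\mathsf c=(ka-\frac12)/r$, \eqref{dirac} reads $D_t\phi=\partial_rP+\mathsf cP$ and $D_tP=\partial_r\phi-\mathsf c\phi$. Define
\begin{equation}\label{Zdef}
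Z_\pm=(D_t\pm\partial_r)\phi=\partial_r\Psi_\pm+\mathsf cP.
\end{equation}
Using $[D_t,\partial_r]=-i\partial_rA$, we find
\[
(D_t\mp\partial_r)Z_\pm=-(\partial_r\mathsf c+\mathsf c^2)\phi+(\partial_t\mathsf c)P-i(\partial_rA)\Psi_\pm.
\]
By \eqref{nx} and \eqref{nt}, this is
\begin{gather}
(D_t\mp\partial_r)Z_\pm+W\phi=G_\pm,\label{Zeq}\\
G_\pm=\frac{2k\alpha}{r^2}\phi+\frac k{r^{3/2}}\big[\Re(\bar\varphi P)P-\Re(\bar\varphi\phi)\phi\big]-i\Big(\frac{k\Im(\bar P\varphi)}{r^{3/2}}+\frac{\Im(\bar P\phi)}r\Big)\Psi_\pm.\nonumber
\end{gather}
The square bracket and $\Im(\bar P\phi)$ are real bilinear in $(\Psi_+,\Psi_-)$. Therefore
\begin{equation}\label{G}
\begin{aligned}
|G_\pm|&\lesssim r^{-2}|\alpha||\phi|+|\Psi|\big(r^{-3/2}|\Psi_\pm|+r^{-1}|\Psi_\pm|^2\big)\\
&\lesssim|\Psi|\big(r^{-2}+r^{-1}|\Psi_\pm|^2\big).
\end{aligned}
\end{equation}

\subsection{Estimate of the incoming wave}

\begin{lem}\label{lem:in}
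There is $\rho_0\in(0,1]$, depending on $T_*$ and locally uniform in the data, such that
\[
|\mathbf 1_{r>\rho}Z_+(t)|_2\lesssim\epsilon/\rho\qquad\text{for }0<\rho\le2\rho_0,\quad t\in[0,T_*]\cap[0,T_+).
\]
\end{lem}

\begin{proof}
For $0\le t'\le t$, let $R=\rho+t-t'$ and $z(t')=|\mathbf 1_{r>R}Z_+(t')|_2$. By \eqref{Zdef},
\[
\sup_{r>R}|\Psi_+|^2\le2|\Psi_+|_2\,|\mathbf 1_{r>R}\partial_r\Psi_+|_2\lesssim\epsilon(z+\epsilon/R).
\]
The boundary $r=R$ is a characteristic for $Z_+$. So \eqref{Zeq} and \eqref{G} give
\[
\frac{dz}{dt'}\le\frac{C\epsilon}{R^2}+\frac{C\epsilon^2}Rz.
\]
As $C\epsilon^2\le\frac12$, Gronwall's inequality yields
\[
z(t)\lesssim\epsilon/\rho+(1+T_*/\rho)^{1/2}|Z_+(0)|_2.
\]
The norm $|Z_+(0)|_2$ is locally bounded on $\X_\epsilon$. The second term is therefore at most $\epsilon/\rho$ when $\rho$ is small.
\end{proof}

\subsection{Lyapunov/virial functional near the axis}

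\begin{proof}[Proof of Proposition \ref{prop:rad}]
Let $s\in(0,2s_0]$ denote the time elapsed since $t-2s_0$. Thus $s|w|\le2\epsilon^{1/2}$. Fix a smooth cutoff $\chi\ge0$ equal to $1$ on $[0,1]$ and to $0$ on $[\frac32,\infty)$. With a small constant $c_0>0$, set
\[
f_+=(s+r)^3\chi(r/s)^2,\qquad f_-=(s-r)_+^3,\qquad m=c_0s^3(r/s)^{1/2}\chi(2r/s),
\]
and $F_\pm=f_\pm\pm m$. Then $F_\pm\sim f_\pm$. Define
\begin{gather*}
\mathcal K=\sum_\pm\int_0^\infty F_\pm\big(|Z_\pm|^2+W|\phi|^2\big)dr,\qquad\kappa=\mathcal K/s,\\
\mathcal D=s^2\int_0^{s/2}(s/r)^{1/2}\big(|Z_+|^2+|Z_-|^2\big)dr.
\end{gather*}
Since the solution is smooth, $\kappa\to0$ as $s\to0$. We argue under the bootstrap hypothesis $\kappa\le\epsilon$.

\emph{Step 1: coercivity.} By \eqref{rep} on $r<s/2$ and conservation of energy on $r>s/2$, we have $s\|q/r\|\lesssim\kappa^{1/2}+\epsilon$. By \eqref{dest},
\[
(s/r)^{1/4}|\alpha|\le\|\alpha\|_{L^\infty}^{3/4}\big(s\|\alpha/r\|_{L^\infty}\big)^{1/4}\lesssim\kappa^{1/2}+\epsilon.
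\]
Apply Lemma \ref{lem:hardy} with $R=s/2$ to $Lg=D_tq-\frac{k\alpha}rp$. This gives
\[
s\|g/r\|\lesssim\mathcal D^{1/2}+\epsilon+(\kappa^{1/2}+\epsilon)s(|w|+\varrho).
\]
Absorbing the term with $\varrho$, we obtain
\begin{equation}\label{coer}
s\varrho\lesssim\mathcal D^{1/2}+\kappa^{1/2}+\epsilon.
\end{equation}
On $r<s/2$ we have $|f|^2\le2\|f/r\|\|\mathbf 1_{r<s/2}\partial_rf\|$ for $f\in\{p,q\}$. Hence, by \eqref{Zdef},
\begin{equation}\label{sup}
s\nu+s\sup_{r<s/2}(|p|+|q|)\lesssim\mathcal D^{1/2}+\epsilon^{1/2}.
\end{equation}

\emph{Step 2: linear terms.} By \eqref{Zeq},
\begin{multline*}
\frac{d\mathcal K}{ds}=\sum_\pm\int_0^\infty\Big(|Z_\pm|^2(\partial_s\mp\partial_r)F_\pm+|\phi|^2(\partial_s\pm\partial_r)(F_\pm W)\\
+2F_\pm\Re(\bar Z_\pm G_\pm)\Big)dr.
\end{multline*}
There is no boundary term, since $|Z_\pm|^2+W|\phi|^2=O(r)$ at the origin.

Consider the contribution of $f_\pm$ to the first two terms. The function $(\partial_s\mp\partial_r)f_\pm$ vanishes, except for the sign $+$ on $s\le r\le\frac32s$, where it is $O(s^2)$. This costs $O(\epsilon^2)$ by Lemma \ref{lem:in}. The terms containing $\partial_sW$ cost
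\[
C|\dot\mu|\mathcal K\lesssim(\mathcal D^{1/2}+\epsilon^{1/2})\kappa.
\]
By \eqref{rep}, the remaining coefficient of $|\phi|^2$ on $r\le s$ is
\[
12(s^2+r^2)W+(6s^2r+2r^3)\partial_rW\le8r^2W\lesssim1.
\]
On $r\ge s$ it is also $O(1)$. It therefore costs $O(\epsilon^2)$.

The contribution of $\pm m$ to the first two terms is
\[
\int_0^\infty\Big(-\partial_rm\big(|Z_+|^2+|Z_-|^2\big)+\partial_sm\big(|Z_+|^2-|Z_-|^2\big)+2\partial_r(mW)|\phi|^2\Big)dr.
\]
The function $m$ is supported in $r\le\frac34s$, and $\partial_r(mW)\le0$ on $r\le s/2$. So this is at most $-\frac{c_0}2\mathcal D+Cc_0\kappa$. We fix $c_0$ so that $Cc_0\le\frac14$.

\emph{Step 3: nonlinear terms.} On $r<s/2$, the first line of \eqref{G}, together with \eqref{basic} and \eqref{sup}, gives
\[
s^2|\mathbf 1_{r<s/2}G_\pm|_2\lesssim\mathcal D+\epsilon.
\]
This region thus costs $C\kappa^{1/2}(\mathcal D+\epsilon)$.

On $r>s/2$, we use $|\partial_rf_\pm^{1/2}|\lesssim s^{1/2}$ and \eqref{Zdef} to get
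\[
\sup_{r>s/2}f_\pm^{1/2}|\Psi_\pm|^2\lesssim s^{1/2}\epsilon^2+\epsilon\mathcal K^{1/2}\lesssim s^{1/2}.
\]
The second line of \eqref{G} then gives $|\mathbf 1_{r>s/2}f_\pm^{1/2}G_\pm|_2\lesssim\epsilon s^{-1/2}$. This region costs $C\epsilon\kappa^{1/2}$.

\emph{Step 4: closing the bootstrap.} Collecting these bounds and using $\kappa\le\epsilon$, we obtain
\[
\frac{d\mathcal K}{ds}+\frac{c_0}4\mathcal D\le\frac{\mathcal K}{2s}+C\epsilon^2.
\]
Integrating $d(s^{-1/2}\mathcal K)/ds$ from $0$ gives $\kappa\le2C\epsilon^2$, which closes the bootstrap. It follows that $\int_0^{2s_0}\mathcal D\,ds\lesssim\epsilon^2s_0$. Now integrate the square of \eqref{coer} over $s_0\le s\le2s_0$.
\end{proof}

\section{Difference of two blow-up solutions}\label{sec:diff}

Let $u^1,u^2$ be as in Proposition \ref{prop:diff}. In this section $H$, $L$, and $\omega$ refer to $\lambda^1$, and $\varrho$ denotes the sum of the radiation norms of the two solutions. We use the scale-invariant quantities
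\begin{gather*}
b=\frac{\lambda^1}{T-t},\qquad\vartheta=\epsilon^{1/2}+(T-t)\varrho,\qquad U=(T-t)|\delta w|,\qquad\ell=|\delta\mu|,\\
N=\|(\delta g,\delta q)\|,\qquad N_\loc=\|\omega(\delta g,\delta q)\|,\qquad\Sigma=U+\ell+b^{-1/2}N.
\end{gather*}
Let $\sigma=-\log(T-t)$ and $\Theta=\vartheta+\vartheta^2$. By \eqref{basic} and \eqref{trap},
\begin{equation}\label{apri}
b\lesssim\epsilon,\qquad U\lesssim\epsilon^{1/2},\qquad\int_\sigma^{\sigma+1}\Theta\,d\sigma'\lesssim\epsilon^{1/2}.
\end{equation}

\subsection{Estimates of the differences}

In this subsection we fix a time at which $\ell\le1$, and rescale so that $\lambda^1=1$. Then $T-t=1/b$ and $|w^j|\sim b$. Set
\[
\nu=b+\varrho,\quad\varrho_0=\min(\epsilon,\varrho),\quad\widetilde N=N+(b+\varrho_0)\Sigma,\quad\mathcal Z=N_\loc+b\vartheta\Sigma.
\]
The bounds of Section \ref{sec:mod} hold for both solutions with these $\nu$ and $\varrho$. We will repeatedly use
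\begin{equation}\label{rules}
\varrho+\epsilon^{1/2}\nu\lesssim b\vartheta\lesssim\nu,\qquad\widetilde N\lesssim\epsilon^{1/2}\Sigma,\qquad\ell\varrho+\nu\widetilde N\lesssim b\vartheta\Sigma.
\end{equation}
When we expand the difference of a product, a factor without $\delta$ may belong to either solution.

\begin{lem}\label{lem:stat}
We have
\begin{gather}
\|\delta d\|_{H^1_x}+\|\delta p\|+\|\delta\psi\|\lesssim\widetilde N,\qquad\|\omega\,\delta d\|_{H^1_x}\lesssim\mathcal Z,\label{dd}\\
|\delta A^\circ|\lesssim\frac{b\Sigma}{(1+r)^2},\quad|\delta A^\loc|\lesssim\frac{N_\loc+\ell\varrho_0}{(1+r)^2},\quad|\delta A^\far|\lesssim\widetilde N\min(\nu,r^{-1}).\label{dA}
\end{gather}
In particular, $|\delta B|\lesssim\mathcal Z$ and $|\delta A|\lesssim\widetilde N/r$.
\end{lem}

\begin{proof}
Since $|\delta Q|\lesssim\ell H$, equations \eqref{nx} and \eqref{deq} give
\[
|\mathcal A_{\mu^1}\delta d|\lesssim r|\delta q|+\big(|\delta d|+\ell H\big)\big(|d|+r|q|\big).
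\]
We have $|d|\lesssim\varrho_0(1+r)$ and $\|Hq\|\lesssim\varrho_0$. The orthogonality conditions and $2Q\cdot d=-|d|^2$ bound the three functionals in \eqref{ode2}, applied to $\delta d$, by $C\ell\varrho_0+C\epsilon|\delta d|_{x=0}$. After absorbing the terms with a factor $\epsilon$, \eqref{ode2} yields
\[
\|\Omega\,\delta d\|_{H^1_x}\lesssim\|\Omega\,\delta q\|+\ell\varrho_0,\qquad\Omega\in\{1,\omega\}.
\]
This proves \eqref{dd}. The bounds \eqref{dA} follow from the definitions by Cauchy--Schwarz and \eqref{decay}. For the last one we use $\|\mathbf 1_{r>R}(p,\psi)/r\|\lesssim\min(\nu,R^{-1})$.
\end{proof}

\begin{lem}[Modulation estimates for the difference]\label{lem:dmod}
We have
\[
|\delta\Gamma|\lesssim\mathcal Z,\qquad|\delta(\dot w+w^2)|\lesssim\nu\mathcal Z.
\]
\end{lem}

\begin{proof}
Take the difference of \eqref{Gam}. Differences of the explicit profiles contribute $O(\ell\varrho)$. The terms with $\delta g$ and $\delta B$ contribute $O(\mathcal Z)$. The other terms come from products of $d$ with $p$, $A$, or $\dot\mu$. They contribute $O(\nu\widetilde N)$ if $\delta$ falls on $d$, and otherwise
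\[
O\big(\varrho_0(\widetilde N+\mathcal Z+|\delta\Gamma|)\big).
\]
By \eqref{rules}, this proves the first estimate. In particular, $|\delta(w\Xi_0)|\lesssim\nu\mathcal Z$.

Now take the difference of \eqref{wdot}. Note that $|\delta h|\lesssim\ell(1+r)^{-4}H$. So the differences of $e^{i\gamma}$, $H$, $h$, and $K$ contribute $O(\ell\nu\varrho)$. For the remaining terms on the right, Lemma \ref{lem:stat} and \eqref{decay} give
\begin{align*}
\int r^{-1}|\delta(\alpha q)|H&\lesssim\varrho\mathcal Z,\\
\int\big(|A|+|\dot\mu|\big)|\delta g|H&\lesssim\nu N_\loc,\\
\int\big(|\delta A^\circ|+|\delta A^\loc|+|\delta\dot\mu|(1-K)\big)|g|H&\lesssim(b\Sigma+\mathcal Z)\varrho.
\end{align*}
Each is $O(\nu\mathcal Z)$. Finally, since $r^{1/2}H\in L^2$, we have $\int|g|H\lesssim\min(\epsilon,(\epsilon\varrho)^{1/2})$. Hence
\[
\int|\delta A^\far||g|H\lesssim\nu\big((b\epsilon\varrho)^{1/2}+\epsilon\nu\big)\Sigma\lesssim\epsilon^{1/2}\nu^2\Sigma\lesssim\nu\mathcal Z.\qedhere
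\]
\end{proof}

\begin{lem}[Energy estimate for the difference]\label{lem:den}
For a small constant $c_1>0$, the functional $\mathcal N=N^2+c_1\mathcal M_{\lambda^1}(\delta g,\delta q)$ satisfies $\mathcal N\sim N^2$ and
\[
\dot{\mathcal N}\le-cN_\loc^2+\tfrac12b\mathcal N+Cb^2\Theta\Sigma^2.
\]
\end{lem}

\begin{proof}
By \eqref{gq}, the pair $(\delta g,\delta q)$ solves the system of Lemma \ref{lem:mor}. Let $f^\loc$ collect the source terms of the forms
\[
\frac{\delta K}r(g,q),\qquad\frac{\delta\alpha}rw\Phi,\qquad A^\circ(\delta g,\delta q),\qquad\delta(\Xi\Phi).
\]
By Lemmas \ref{lem:mod} and \ref{lem:dmod}, $|\Xi|\lesssim\nu^2$ and $|\delta\Xi|\lesssim\nu N+\nu^2\Sigma$. So
\[
\|\omega^{-1}f^\loc\|\lesssim\ell\varrho+\nu\widetilde N+\nu^2\Sigma\lesssim b\vartheta\Sigma+\nu^2\Sigma.
\]
The other terms make up $f^\far$. They are of the forms
\[
\frac{\delta\alpha}r(g,q),\qquad\frac\alpha r(\delta p,\delta q),\qquad B(\delta g,\delta q),\qquad(\delta A)(g,q).
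\]
By \eqref{basic}, \eqref{Aest}, and Lemma \ref{lem:stat},
\[
\|f^\far\|\lesssim\varrho\widetilde N\lesssim\varrho N+\nu^2\Sigma.
\]
The orthogonality conditions for $g^1$ and $g^2$ give $|\int(\delta g)H|=|\int g\,\delta h|\lesssim\ell\varrho$.

The homogeneous system conserves $N^2$. Lemma \ref{lem:mor} and $|\dot\lambda^1|\lesssim\nu$ now give
\[
\dot{\mathcal N}\le-cc_1N_\loc^2+Cc_1bN^2+C\big(b\vartheta\Sigma N_\loc+\varrho N^2+\nu^2N\Sigma+\ell^2\varrho^2\big).
\]
Fix $c_1$ so that $\mathcal N\sim N^2$ and the second term is at most $\frac12b\mathcal N$. We have $\varrho N^2\le b^2\vartheta\Sigma^2$ and
\[
\nu^2N\Sigma\le b^{5/2}(1+\vartheta)^2\Sigma^2\lesssim b^2\Theta\Sigma^2.
\]
Young's inequality for $b\vartheta\Sigma N_\loc$ completes the proof.
\end{proof}

\subsection{Lyapunov functional and conclusion}

\begin{proof}[Proof of Proposition \ref{prop:diff}]
Let a prime denote $d/d\sigma$. Put
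\[
M=N_\loc/b,\qquad Y=\mathcal N/b,\qquad\mathcal U=(T-t)\delta w.
\]
Suppose for the moment that $\ell\le1$. By \eqref{trap}, $-(T-t)(w^1+w^2)=2+O(\epsilon^{1/2})$, where superscripts label the solutions. So Lemma \ref{lem:dmod} gives
\[
|\mathcal U'-\mathcal U|\lesssim(1+\vartheta)M+\Theta\Sigma,\qquad|(\delta\mu)'-\mathcal U|\lesssim M+\vartheta\Sigma.
\]
Moreover, $(\log b)'=1+(T-t)\Re\dot\mu^1=O(\vartheta)$. Using Lemma \ref{lem:den} and Young's inequality, we obtain
\begin{align*}
(U^2)'&\ge\tfrac32U^2-C_1M^2-C\Theta\Sigma^2,\\
(\ell^2)'&\le\tfrac12\ell^2+4U^2+CM^2+C\Theta\Sigma^2,\\
Y'&\le\tfrac12Y-cM^2+C\Theta\Sigma^2.
\end{align*}
For a large constant $C_2$, the function $V=\frac1{16}\ell^2+C_2Y$ therefore satisfies
\[
V'\le\tfrac12V+\tfrac14U^2-2C_1M^2+C\Theta\Sigma^2,\qquad\Sigma^2\sim U^2+V.
\]

Since $\Theta$ is small only on average, we absorb it into a weight. Let $\beta$ solve $\beta'=-\beta+C_3\Theta$ with $\beta=0$ at $t=0$, and define
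\[
\mathcal I=(1+\beta)U^2-(1-\beta)V.
\]
Choose $C_3$ so large that the term $C_3\Theta(U^2+V)$ in $\mathcal I'$ dominates the errors $C\Theta\Sigma^2$. By \eqref{apri}, $0\le\beta\le\frac1{10}$ for small $\epsilon$. The terms in $M^2$ then have a nonnegative sum, and
\[
\mathcal I'\ge\tfrac32(1+\beta)U^2-(1-\beta)\big(\tfrac12V+\tfrac14U^2\big)-\beta(U^2+V)\ge\mathcal I.
\]

Whenever $\mathcal I>0$, we have $\ell\lesssim U\lesssim\epsilon^{1/2}$, so the assumption $\ell\le1$ is satisfied. If $\mathcal I$ were positive at $t=0$, it would thus stay positive and grow at least like $e^\sigma$ as $t\to T$. This contradicts the bound on $U$ in \eqref{apri}. Hence $U^2\le V$ at $t=0$, which is the desired estimate.
\end{proof}

\end{document}
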